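\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=30mm,vmargin=25mm]{geometry}
\usepackage{amssymb,amsthm,enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\mk}{\mathfrak}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OP}{O_{\mathbf{P}}}
\newcommand{\oP}{o_{\mathbf{P}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Measure equivalence and solvable groups]{Integrable measure equivalence and solvable groups of finite rank}
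\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finitely generated group that is integrably measure equivalent to a torsion-free solvable group of finite rank is virtually solvable of finite rank, modulo a locally finite normal subgroup. This applies to quasi-isometric groups, and implies that the class of virtually solvable groups of type $\FP_\infty$ is closed under quasi-isometry.
\end{abstract}

\maketitle

\section{Introduction}

The large-scale geometry of a compactly generated locally compact group is unchanged when we pass to a closed cocompact subgroup or to a quotient with compact kernel. Cornulier \cite{Co} named the resulting equivalence relation commability. He classified the focal groups (the amenable non-elementary hyperbolic groups) up to commability, and conjectured that their quasi-isometry classes are no larger than their commability classes.

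Focal groups have no lattices, but they are the pieces from which the envelopes of many solvable groups are assembled. The lattices of SOL, the groups $\mathrm{BS}(1,n)$ and the lamplighter groups are all lattices in fibre products of two focal groups, contracted in opposite directions. A basic question behind this subject is thus the following: what is the algebraic structure of a group that has the large-scale geometry of a solvable group? We answer it for torsion-free solvable groups of finite rank, under a hypothesis that is much weaker than quasi-isometry.

\begin{defn}
Two finitely generated groups $\Gamma,\Lambda$ are {\em integrably measure equivalent} if they have commuting measure-preserving actions on a nonzero standard measure space, with fundamental domains $X_0$ (for $\Gamma$) and $Y_0$ (for $\Lambda$) of finite measure, such that the associated cocycles $c_0:\Lambda\times X_0\to\Gamma$ and $c_0':\Gamma\times Y_0\to\Lambda$ have integrable word lengths $|c_0(\lambda,\cdot)|$ and $|c_0'(\gamma,\cdot)|$ for all $\lambda,\gamma$.
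\end{defn}

Quasi-isometric amenable groups satisfy this condition, even with bounded cocycles \cite[\S2.1]{Sh}. Some integrability is needed for rigidity, since all infinite amenable groups are measure equivalent.

Let $\mathcal{R}$ be the class of finitely generated groups having a finite index subgroup that is torsion-free, solvable and of finite Pr\"ufer rank. Equivalently, these are the finitely generated virtually solvable groups that are linear over $\Q$; see \cite{LR}. The class contains the polycyclic groups, the solvable groups of type $\FP_\infty$, and infinitely presented groups such as $\Z[1/6]\rtimes_{2/3}\Z$. As in \cite{Co}, $\Lambda^\sharp$ denotes the elliptic radical, which for a discrete group is the largest locally finite normal subgroup.

\begin{thm}\label{main}
Let $\Lambda$ be a finitely generated group that is integrably measure equivalent to a group in $\mathcal{R}$. Then $\Lambda$ is elementary amenable of finite Hirsch length, and $\Lambda/\Lambda^\sharp$ belongs to $\mathcal{R}$.
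\end{thm}

\begin{cor}\label{qi}
Let $\Gamma,\Lambda$ be quasi-isometric finitely generated groups.
\begin{enumerate}[(1)]
\item\label{q1} If $\Gamma\in\mathcal{R}$, then $\Lambda/\Lambda^\sharp\in\mathcal{R}$. In particular, if $\Lambda$ is virtually torsion-free, then $\Lambda\in\mathcal{R}$.
\item\label{q2} If $\Gamma$ is virtually solvable of type $\FP_\infty$, then so is $\Lambda$.
\item\label{q3} If $\Gamma$ is virtually polycyclic, then so is $\Lambda$.
\end{enumerate}
\end{cor}

\begin{example}
The radical cannot be omitted. The group $\mathrm{BS}(1,60)$ is integrably measure equivalent to $(\Z/60\Z)\wr\Z$ \cite{DKLT}, which has a Cayley graph in common with $\mathrm{Alt}_5\wr\Z$ \cite{Dyu}. Le Boudec and Tessera \cite{LT} showed that even a group quasi-isometric to a member of $\mathcal{R}$ can fail to be virtually solvable.
\end{example}

Part (\ref{q3}) of the corollary is not new. It was conjectured by Eskin, Fisher and Whyte, established in special cases in \cite{EFW,Dy,Pe,DFX}, and is the main theorem of the recent preprint \cite{OAI}. Our proof does not rely on these works. Part (\ref{q2}) contains in addition the algebraic conclusion of the rigidity theorems of Farb and Mosher \cite{FM1,FM2} that groups quasi-isometric to $\mathrm{BS}(1,n)$, or to a finitely presented non-polycyclic abelian-by-cyclic group, are virtually solvable. For nilpotent groups, Theorem \ref{main} follows from Gromov's theorem and Bowen's invariance of growth \cite[Appendix]{Au}. We do not know of an earlier case of Theorem \ref{main} with exponential growth. We do not address the classification of the members of $\mathcal{R}$ up to quasi-isometry.

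The proof begins by replacing $\Gamma$ with a commable locally compact group $G$, which has a height homomorphism $h:G\to\Z^d$ with nilpotent kernel. Following Furman's approach to semisimple lattices \cite{Fu,BFS}, we use $\Lambda$ to build a coupling of $G$ with itself. The main step is the following result; its terms are defined in Sections \ref{s_model} and \ref{s_coup}.

\begin{thm}\label{height}
Let $G$ be a model group with height $h:G\to A$. There is a finite subgroup $\mathcal{W}\subset\GL(A)$ with the following property. For the cocycle $\alpha:G\times Z\to G$ of any integrable self-coupling of $G$, there are measurable maps $L:Z\to\mathcal{W}$ and $\varphi:Z\to A$, with $L$ invariant, such that for all $g\in G$ and almost all $z$,
\[h(\alpha(g,z))=L(z)h(g)+\varphi(gz)-\varphi(z).\]
\end{thm}

Cohomological methods \cite{Sh,CT} control such a cocycle up to a sublinear error. Here the error is bounded in probability. This precision lets us transport a family of approximate subgroups from $G$ to $\Lambda$ with a uniform doubling constant, and then apply the theorem of Breuillard, Green and Tao \cite{BGT}.

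\setcounter{tocdepth}{1}
\tableofcontents

\section{Generalities on model groups}\label{s_model}

\subsection{Definition and first properties}

Absolute values on local fields are normalized to be the modulus of multiplication. We write $\vol$ for Haar measures and $|g|$ for word length with respect to a compact symmetric generating neighborhood of the identity.

Consider the following data.
\begin{itemize}
\item A finite-dimensional normed real vector space $A$, and a lattice $T\subset A$.
\item Finitely many finite-dimensional nilpotent Lie algebras $\mk{u}_v$ over local fields $\mathbf{K}_v$, where $\mathbf{K}_\infty=\R$ and the other fields are non-archimedean. In positive characteristic, $\mk{u}_v$ is assumed to be abelian.
\item Lie algebra gradings $\mk{u}_v=\bigoplus_{\chi\in A^*}\mk{u}_{v,\chi}$. We put $\mk{u}=\bigoplus_v\mk{u}_v$ and $\mk{u}_\chi=\bigoplus_v\mk{u}_{v,\chi}$, and call $\chi$ a {\em weight} if $\mk{u}_\chi\neq0$.
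\item An action $\tau$ of $T$ by automorphisms of $\mk{u}$, trivial on $\mk{u}_0$, such that $\tau(t)$ acts on $\mk{u}_{v,\chi}$ by a scalar of absolute value $e^{\chi(t)}$.
\item A surjective Lie algebra homomorphism $\pi:\mk{u}_\infty\to A$ vanishing on $\mk{u}_{\infty,\chi}$ for all $\chi\ne0$.
\end{itemize}
We assume that the weights span $A^*$, that $\mk{u}_v$ is generated by its nonzero weight spaces for $v\ne\infty$, and that
\begin{equation}\label{unimod}\sum_{v,\chi}\dim(\mk{u}_{v,\chi})\,\chi=0.\end{equation}

\begin{defn}
Let $U=\exp(\mk{u})$. The {\em model group} attached to these data is
\[G=\{(u,t)\in U\rtimes_\tau T\mid \pi(\log u_\infty)=t\}.\]
Its {\em height} is the homomorphism $h(u,t)=t$. An element of $A$ is {\em regular} if no nonzero weight vanishes on it.
\end{defn}

\begin{example}
If $\mk{u}$ is abelian and $\mk{u}_0=A$, then $G=(\bigoplus_{\chi\neq0}\mk{u}_\chi)\rtimes T$. This gives $\R^2\rtimes\Z\subset\mathrm{SOL}$, as well as the usual envelopes of $\mathrm{BS}(1,n)$ and of $(\Z/p\Z)\wr\Z$. In general, the bracket with $\mk{u}_{\infty,0}$ accounts for Jordan blocks.
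\end{example}

The kernel $N=\exp(\mk{n})$ of $h$ is open and nilpotent, and $G$ is unimodular by \eqref{unimod}. Also by \eqref{unimod}, $\max_\chi\chi(x)>0$ for every nonzero $x\in A$.

Let $C\subset G_0$ be the subgroups of $G$ defined by $u\in\exp(\mk{u}_{\infty,0})$ and by $u\in\exp(\mk{u}_0)$ respectively. The sets $\exp(\mk{u}_\chi)$, $\chi\neq0$, generate a closed normal subgroup $E\subset N$. We have $G=EC$, and $E_0=E\cap G_0$ has Lie algebra $\mk{e}_0=\sum_{\chi\neq0}[\mk{u}_\chi,\mk{u}_{-\chi}]$. Each $\exp(\mk{u}_\chi)$, $\chi\ne0$, is contracted by some element of $C$. Hence $G$ is compactly generated, and Mautner's lemma gives:

\begin{lem}\label{mautner}
In a probability-preserving action of $G$, every $C$-invariant measurable function is $G$-invariant.\qed
\end{lem}

The group $C$ is closed and cocompact in the nilpotent Lie group $\exp(\mk{u}_{\infty,0})$; let $|\cdot|_C$ be its word length. Fix a linear section $\sigma:A\to\mk{u}_{\infty,0}$ of $\pi$, and put $s_t=(\exp\sigma(t),t)\in C$ for $t\in T$. Then $|s_t|_C=O(|t|)$, and
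\begin{equation}\label{adst}\Ad(s_t)=\tau(t)\,e^{\ad\sigma(t)}\quad\text{on }\mk{n}.\end{equation}
By Guivarc'h's estimates \cite{Gu}, $\mk{n}\cap\mk{u}_{\infty,0}$ has a basis $(f_j)$ such that, for some integers $w_j\geq1$,
\begin{equation}\label{ballbox}1+\Big|\exp\sum x_jf_j\Big|_C\asymp1+\max_j|x_j|^{1/w_j}.\end{equation}
The same estimates give $|c^kc'c^{-k}|_C=o(|k|)$ for all $c,c'\in C$.

For $g=(u,t)$, put $\|g\|=\max(2,|\log u|)$, for some fixed norm on $\mk{u}$. If $g=g_1\cdots g_k$ and $|h(g_1\cdots g_i)|\le R$ for all $i$, the Campbell--Hausdorff formula gives
\begin{equation}\label{norm}\log\|g\|\le\kappa_0\big(\log k+R+\max_i\log\|g_i\|\big),\end{equation}
where $\kappa_0$ depends only on $G$. The term $R$ can be dropped if all $g_i$ belong to $G_0$. In particular $\log\|g\|=O(1+|g|)$, and $\|c\|$ is polynomially bounded in $|c|_C$ for $c\in C$.

\subsection{Envelopes of groups of finite rank}

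Say that a discrete group is {\em modelled on $G$} if it is a cocompact lattice in a second countable locally compact group $\hat G$ that contains $G$ as a closed cocompact normal subgroup. The next proposition is a variant of a standard construction; compare \cite{CT}.

\begin{prop}\label{envelope}
Every group in $\mathcal{R}$ has a finite index subgroup that is modelled on a model group.
\end{prop}
\begin{proof}
We freely pass to finite index subgroups. So let $\Gamma\subset\GL_n(\Q)$ have a connected solvable Zariski closure, let $F$ be the subgroup of its unipotent elements, and assume $\Gamma/F=\Z^k$. Let $\mathbb{U}\rtimes\mathbb{S}$ be the Zariski closure of $\Gamma$ in $\GL_n\times\mathbb{G}_a^k$, with $\mathbb{U}$ unipotent and $\mathbb{S}$ a $\Q$-torus. Let $\mathbb{F}$ be the Zariski closure of $F$. The quotient by $\mathbb{F}$ is commutative and $\dim(\mathbb{U}/\mathbb{F})\le k$. Hence the projection $\pi:\mathbb{U}\to\mathbb{G}_a^k$ is $\mathbb{S}$-invariant with kernel $\mathbb{F}$. The elements of $\Gamma$ have the form $(u,s(\pi(u)))$ for some homomorphism $s:\Z^k\to\mathbb{S}(\Q)$. For some $m$, all the corresponding vectors $\log u$ have coordinates in $\Z[1/m]$.

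Let $v$ range over $\infty$ and the primes $p$ dividing $m$. Grade the Lie algebra of $\mathbb{U}(\Q_v)$ by the logarithms $\chi$ of the absolute values of the eigenvalues of $s$, viewed as linear forms on $\R^k$. Let $\hat T\subset\R^k$ be the closed subgroup on which every $p$-adic weight takes values in $(\log p)\Z$. We can assume $\Z^k\subset\hat T$. For $t\in\hat T$, let $\tau(t)$ act on a real weight space by $e^{\chi(t)}$ and on a $p$-adic one by $p^{-\chi(t)/\log p}$. The automorphisms $s(t)\tau(t)^{-1}$, $t\in\Z^k$, commute and are semisimple with eigenvalues of absolute value 1. Their closure is thus a compact group $\mathcal{K}$, which commutes with $\tau$ and preserves $\pi$.

Let $E_p\subset\mathbb{U}(\Q_p)$ be the normal subgroup generated by the nonzero weight spaces. The action $\tau$ is trivial on $\mathbb{U}(\Q_p)/E_p$. As $\Gamma$ is finitely generated, the $u$-components of its elements lie in a $\mathcal{K}$-invariant subgroup $U'_p\supset E_p$ with $U_p'/E_p$ compact. So $\Gamma$ embeds discretely in
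\[\hat G=\Big\{(u,t,q)\in\Big(\mathbb{U}(\R)\times\prod U_p'\Big)\rtimes(\hat T\times\mathcal{K})\;\Big|\;\pi(u_\infty)=t\Big\}.\]

To see that it is cocompact, let $F_0$ be a finitely generated Zariski dense subgroup of $F$. It is a cocompact lattice in $\mathbb{F}(\R)$, and its closure in $\prod\mathbb{F}(\Q_p)$ is compact and open. Hence the closure $\bar F$ of $F$ in this product is open, and $F$ is cocompact in $\mathbb{F}(\R)\times\bar F$. Being open and normalized by $\Gamma$, the group $\bar F$ contains the contraction group in $\mathbb{F}(\Q_p)$ of every element of $\Gamma$. These contraction groups generate an algebraic subgroup, which is normalized by $\mathbb{U}\rtimes\mathbb{S}$ by Zariski density. All weights vanish on the quotient, so this subgroup contains $E_p$. Thus $\bar F$ is cocompact in $\prod U_p'$, and $\Gamma$ is cocompact in $\hat G$.

Finally let $A$ be the quotient of $\R^k$ by the common kernel of the weights, and let $T$ be a lattice of $A$ contained in the image of $\hat T$. The elements $(u,t,1)$ such that $u_p\in E_p$ for all $p$ and $t$ projects into $T$ form a closed cocompact normal subgroup $G$ of $\hat G$. It is unimodular because $\hat G$ is, which gives \eqref{unimod}. So $G$ is a model group.
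\end{proof}

\section{Boxes}

From now on $G$ is a model group. A subset of $\mk{n}$ is called {\em convex} if it is a product of a symmetric convex set in the real factor and of submodules over the valuation rings in the other factors. Its dilate by $\kappa\ge1$ is obtained by multiplying each factor by the scalars of absolute value $\le\kappa$.

Fix a basis $(e_i)$ of $\mk{n}$, each vector of which lies in some $\mk{u}_{v,\chi}$. Let $\rho\ge1$, let $\Delta=(t_1,\dots,t_m)\in T^m$, and put $t_0=0$. The {\em generators} attached to $(\Delta,\rho)$ are the vectors
\[\Ad(s_{t_k}^{-1})e_i\quad(0\le k\le m)\qquad\text{and}\qquad\rho^{w_j}f_j.\]
An {\em atom} is an element $\exp(xX)$, where $X$ is a generator and $|x|\le1$.

For each $v$, take the free nilpotent Lie algebra over $\mathbf{K}_v$, of the same class as $\mk{u}_v$, on symbols indexing the generators that lie in $\mk{u}_v$. The sum $\mk{f}$ of these algebras depends only on $m$, and $(\Delta,\rho)$ determines a surjective homomorphism $\mk{f}\to\mk{n}$. In $\exp(\mk{f})$, the products of a sufficiently large fixed number of atoms cover a neighborhood of the identity. Indeed, the iterated commutator of $\exp(xX_1),\exp(X_2),\dots$ has as derivative at $x=0$ the corresponding bracket modulo longer ones, so the inverse function theorem applies. Fix a compact convex neighborhood $D$ of $0$ in $\mk{f}$ such that $\exp(D)$ is covered in this way.

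\begin{defn}
The {\em box} $\Omega(\Delta,\rho)\subset\mk{n}$ is the image of $D$.
\end{defn}

\begin{lem}\label{box}
Given $m$ and $\kappa\geq 1$, there is $\kappa'$ such that the following hold for $\Omega=\Omega(\Delta,\rho)$ whenever $|t_k|\le\kappa\rho$ for all $k$.
\begin{enumerate}[(1)]
\item\label{b1} Every element of $\exp(\Omega)$ is a product of at most $\kappa'$ atoms, and the generators lie in $\kappa'\Omega$.
\item\label{b2} We have $\exp(\kappa\Omega)^2\subset\exp(\kappa'\Omega)$ and $\vol(\kappa\Omega)\le\kappa'\vol(\Omega)$. Both $[\kappa\Omega,\kappa\Omega]$ and $\Ad(\exp(\kappa\Omega))(\kappa\Omega)$ lie in $\kappa'\Omega$.
\item\label{b3} If $|g|\le\kappa$, then $\Ad(g)\Omega\subset\kappa'\Omega$. If each entry of $\Delta'\in T^m$ is within distance $\kappa$ of an entry of $\Delta$, then $\Omega(\Delta',\rho)\subset\kappa'\Omega$.
\item\label{b4} Suppose that some $t_k$ satisfies $|\chi(t_k)|\ge\rho/\kappa$ for all nonzero weights $\chi$. Then $\exp(\kappa'\Omega)$ contains all products $cn$ with $c\in C\cap N$, $n\in E_0$, $|c|_C\le\kappa\rho$ and $\log\|n\|\le\rho/\kappa'$.
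\end{enumerate}
\end{lem}
\begin{proof}
The inequality between volumes is clear. The rest of (\ref{b1}) and (\ref{b2}) holds in $\mk{f}$ by compactness and by the choice of $D$. By \eqref{ballbox}, the elements of $C\cap N$ of length $O(\rho)$ lie in $\exp(O(1)\Omega)$.

For (\ref{b3}), by (\ref{b2}) it is enough to check the inclusions on generators, and we can suppose $g\in C$. The vector $\Ad(g)(\rho^{w_j}f_j)$ is the logarithm of an element of $C\cap N$ of length $O(\rho)$. The other vectors to be considered have the form $\Ad(c^{-1})e_i$, where $c\in C$, $|c|_C=O(\rho)$, and $h(c)=t_k+\delta$ with $\delta$ bounded. Write $c=s_\delta s_{t_k}n$, so that $n\in C\cap N$ has length $O(\rho)$. Then $\Ad(s_{t_k}^{-1})\Ad(s_\delta^{-1})e_i\in O(1)\Omega$, and (\ref{b2}) takes care of $\Ad(n^{-1})$.

For (\ref{b4}), if $\chi(t_k)<0$, then by \eqref{adst} a bounded dilate of $\Omega$ contains the ball of radius $e^{\rho/2\kappa}$ in $\mk{u}_\chi$. Taking brackets with the unit ball of $\mk{u}_{-\chi}$, we get the same for $\mk{e}_0$.
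\end{proof}

For $m=1$ we need the volume up to a bounded factor.

\begin{lem}\label{volume}
There is a function $V:A\to\R$, which is a maximum of finitely many linear forms and is positive outside $0$, with the following property. Every point of some dense open subset $A_{\mathrm{gen}}\subset A$ has a neighborhood $O$ on which $V$ equals a linear form $\ell$, and such that, for some integer $a$,
\[\log\vol\Omega(t,\rho)=\ell(t)+a\log\rho+O(1)\qquad(t\in T\cap\rho O,\ \rho\to\infty).\]
\end{lem}
\begin{proof}
Use a basis of $\mk{f}$ made of brackets. Up to a bounded factor, $\vol\Omega(t,\rho)$ is the product over $v$ of the largest absolute value of a maximal minor of $\mk{f}_v\to\mk{n}_v$. By \eqref{adst}, it is therefore comparable to $\max_\ell e^{\ell(t)}|P_\ell(t,\rho)|$, where $\ell$ ranges over a finite set of linear forms and the $P_\ell$ are nonzero vector-valued real polynomials. Let $V$ be the maximum of these forms. Let $A_{\mathrm{gen}}$ be the set of $x$ at which the maximum is attained by a single $\ell$, and such that the top degree part of $P_\ell$ does not vanish at $(x,1)$. The estimate follows.

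A bounded dilate of the box contains the unit ball of $\mk{n}$ and, for each weight $\chi$, a vector of norm at least $e^{-\chi(t)-o(\rho)}$. So $V\ge\max_\chi(-\chi)$ on $A_{\mathrm{gen}}$, and hence everywhere.
\end{proof}

We define $\mathcal{W}=\{L\in\GL(A)\mid V\circ L=V\}$. This group is finite, since it preserves a compact polytope with nonempty interior.

\section{Generalities on couplings}\label{s_coup}

A {\em coupling} of two unimodular second countable locally compact groups $G_1,G_2$ is a nonzero standard measure space $\Sigma$ with commuting measure-preserving actions, written $g\cdot\omega$ for $G_1$ and $g'*\omega$ for $G_2$, of the following kind. There is an identification $\Sigma=Z\times G_2$, where $Z$ has a finite $G_1$-invariant measure, in which
\[g\cdot(z,g_2)=(gz,\alpha(g,z)g_2),\qquad g'*(z,g_2)=(z,g_2g'^{-1})\]
for a cocycle $\alpha:G_1\times Z\to G_2$. Symmetrically, $\Sigma=Z'\times G_1$, with a cocycle $\alpha':G_2\times Z'\to G_1$. We refer to \cite[Appendix A]{BFS}. Changing the identification replaces $\alpha$ by any cohomologous cocycle $\theta(gz)^{-1}\alpha(g,z)\theta(z)$. We write $\PP$ for the normalized measure on $Z$. Identities between cocycles hold almost everywhere for each group element.

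We call the coupling {\em integrable} if, for suitable identifications, the functions $|\alpha(g,\cdot)|$ with $|g|\le1$ are dominated by one integrable function, and likewise for $\alpha'$. Almost every ergodic component of an integrable coupling is an integrable coupling.

\begin{lem}\label{count}
Let $B$ be a compact symmetric neighborhood of $1$ in $G_2$ and let $\eps>0$. There is $\kappa$ with the following property. Let $S\subset G_1$ be measurable, and let $(S'_z)_{z\in Z}$ be a measurable family of subsets of $G_2$ with $\vol(BS'_zB)\le r$. If $\PP(\alpha(g,z)\in S'_z)\ge\eps$ for all $g\in S$, then $\vol(S)\le\kappa r$.
\end{lem}
\begin{proof}
Choose a compact $B'\subset G_1$ such that $\Sigma'=Z'\times B'$ contains a proportion $\ge1-\eps/2$ of $Z\times B$. Fix $g\in S$. Pick $\omega=(z,b)\in Z\times B$ and $b'\in B$ uniformly and independently, and put $g'=b'^{-1}\alpha(g,z)b$. Then $g\cdot(g'*\omega)=(gz,b')$ is uniform in $Z\times B$. So with probability $\ge\eps/2$, this point is in $\Sigma'$ and $g'\in BS'_zB$. Given $\omega$, the law of $g'$ has density at most $1/\vol(B)$. Given $\omega$ and $g'$, the set of $g$ such that $g\cdot(g'*\omega)\in\Sigma'$ has measure $\vol(B')$. Integrating over $g\in S$, we obtain $\eps\vol(S)/2\le r\vol(B')/\vol(B)$.
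\end{proof}

The next lemma is due to Moore and Schmidt \cite{MS}.

\begin{lem}\label{ms}
Let $\gamma$ be a cocycle over a probability-preserving action on $Z$, with values in $R=\Z^d$ or $\R^d$. If the family of random variables $\gamma(g,\cdot)$ is tight, then $\gamma$ is a coboundary.
\end{lem}
\begin{proof}
Let $B$ be the unit ball of $R$. In $L^2(Z\times R)$, with the skew product action, take the element $f$ of least norm in the closed convex hull of the orbit of $1_{Z\times B}$. It is invariant and nonnegative, and tightness implies $\int f(z,\cdot)=\vol(B)$ almost everywhere. The least medians of the coordinates for the density $f(z,\cdot)$ define a transfer function.
\end{proof}

We use the following notation for random variables $X$ that depend on $\rho\to\infty$ and possibly on other parameters. We write $X=\OP(r)$ if $\limsup_\rho\sup\PP(|X|>\kappa r)$ tends to 0 as $\kappa\to\infty$, and $X=\oP(r)$ if it vanishes for all $\kappa>0$. The supremum is over the other parameters.

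\section{A normal form for self-couplings}\label{s_normal}

In this section, $\alpha:G\times Z\to G$ is the integrable cocycle of an {\em ergodic} integrable coupling of $G$ with itself. We abbreviate $h\circ\alpha$ to $h\alpha$.

\begin{lem}\label{drift}
There is $L\in\GL(A)$ such that, for every $c\in C$ and almost every $z$, we have $h\alpha(c^k,z)/k\to Lh(c)$ as $|k|\to\infty$.
\end{lem}
\begin{proof}
The limit exists by Birkhoff's theorem. For $c'\in C$ we have
\[h\alpha(c^k,c'z)+h\alpha(c',z)=h\alpha(c^kc'c^{-k},c^kz)+h\alpha(c^k,z).\]
Since $|c^kc'c^{-k}|=o(|k|)$, the limit is $C$-invariant. By Lemma \ref{mautner} it is the constant $\mathcal{L}(c)=\int h\alpha(c,\cdot)\,d\PP$, and $\mathcal{L}:C\to A$ is a homomorphism.

We claim that $|h(c)|\le\kappa|\mathcal{L}(c)|$, with $\kappa$ independent of $c$. Let $B$ be a compact symmetric neighborhood of 1 in $N$, and put $S=Bc^kBc^{-k}$. For every nonzero weight $\chi$, the set $c^kBc^{-k}$ contains a ball of radius $e^{k\chi(h(c))-o(k)}$ in a one-parameter subgroup. Hence $\vol(S)\ge e^{k\chi(h(c))-o(k)}$.

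For $g\in S$, the cocycle identity expresses $\alpha(g,z)$ as a product of $2k+2$ elements. By integrability, the largest of their lengths is $\oP(k)$. By the first paragraph, all partial products have height at most $4k|\mathcal{L}(c)|+\oP(k)$. Fix $\eps>0$ and put $R=k(|\mathcal{L}(c)|+\eps)$. By \eqref{norm}, for large $k$ and with probability $\ge1/2$, both $|h\alpha(g,z)|$ and $\log\|\alpha(g,z)\|$ are at most $\kappa_1R$. These conditions define a set $S'$ with $\vol(BS'B)\le e^{\kappa_2R}$, where $\kappa_1,\kappa_2$ depend only on $G$. Lemma \ref{count} gives $\chi(h(c))\le\kappa_2(|\mathcal{L}(c)|+\eps)$, and the claim follows.

The image of $(h,\mathcal{L})$ is cocompact in its linear span in $A\times A$, so the inequality holds on the whole span. Thus the span projects onto the first factor and injectively to the second. It is therefore the graph of an invertible linear map.
\end{proof}

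The next step is a standard reduction in the manner of Oseledets.

\begin{lem}\label{straight}
The cocycle $\alpha$ is cohomologous, through a map $Z\to N$, to a cocycle sending $C\times Z$ into $G_0$.
\end{lem}
\begin{proof}
Let $(\mk{u}^j)_{j\geq1}$ be the lower central series of $\mk{u}$. Let $G^j\subset G$ be defined by $\log u\in\mk{u}_0+\mk{u}^j$, so that $G^1=G$ and $G^j=G_0$ for large $j$. Let $M_j$ be the sum of the nonzero weight spaces of $\mk{u}^j/\mk{u}^{j+1}$. Projection gives a homomorphism $(\xi_j,h):G^j\to M_j\rtimes T$, and $G^{j+1}=\{\xi_j=0\}$.

Choose $a\in C$ such that $Lh(a)$ is regular. Call a function $f$ on $Z$ tempered if the norm of $f(a^kz)$ is at most $e^{o(|k|)}$ for almost every $z$. By integrability, $\alpha(a,\cdot)$ is tempered. Suppose that it is tempered with values in $G^j$, and put $f=\xi_j(\alpha(a,\cdot))$. The equation
\[p(az)=f(z)+\tau(h\alpha(a,z))\,p(z)\]
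has a tempered solution $p:Z\to M_j$. Indeed, according to whether $\chi(Lh(a))$ is negative or positive, its component of weight $\chi$ is
\[\sum_{k\ge0}\tau(h\alpha(a^k,a^{-k}z))f_\chi(a^{-k-1}z)\qquad\text{or}\qquad-\sum_{k\ge0}\tau(-h\alpha(a^{k+1},z))f_\chi(a^kz).\]
By Lemma \ref{drift}, the $k$th term at the point $a^nz$ is at most $e^{-k|\chi(Lh(a))|+o(|n|+k)}$, which proves convergence and temperedness. Lift $M_j$ linearly into $\mk{u}^j\cap\mk{n}$ and conjugate $\alpha$ by $\exp(p)$. This does not change $h\alpha$, and the new $\alpha(a,\cdot)$ is tempered with values in $G^{j+1}$. After finitely many steps, $\alpha(a,\cdot)\in G_0$.

We now show by induction on $j$ that $\alpha(g,\cdot)\in G^j$ for all $g\in C$. Assume this for $j$, and let $\xi$ be the component of weight $\chi$ of $\xi_j$. Replacing $a$ by $a^{-1}$ if necessary, we have $\chi(Lh(a))<0$. Put $g_k=a^{-k}ga^k$. The cocycle identity gives
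\begin{equation}\label{contract}\xi(\alpha(g,z))=\tau\big(h\alpha(a^k,a^{-k}gz)\big)\,\xi(\alpha(g_k,a^{-k}z)).\end{equation}
Since $|g_k|=o(k)$, we have $|\alpha(g_k,\cdot)|=\oP(k)$, a property which is invariant under cohomology. So the right-hand side of \eqref{contract} tends to 0 in probability as $k\to+\infty$. Hence $\xi(\alpha(g,\cdot))=0$.
\end{proof}

The following proposition is the key point. It uses unimodularity, in the form of the linear relation \eqref{unimod} between the weights.

\begin{prop}\label{ntight}
The restriction of $h\alpha$ to $N$ is a coboundary.
\end{prop}
\begin{proof}
Take $\alpha$ as in Lemma \ref{straight}. Let $\Phi$ be the set of weights of $M_1$. Fix $\chi\in\Phi$, and a nonzero space $M=(\mk{u}_v/[\mk{u}_v,\mk{u}_v])_\chi$. The group $G$ acts on $M$ by affine maps, $g$ being a similarity of ratio $e^{\chi(h(g))}$, and all translations occur. Put $\eta(g,z)=\alpha(g,z)^{-1}\cdot0\in M$. Then
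\begin{equation}\label{eta}\eta(gg',z)=\eta(g',z)+\tau(-h\alpha(g',z))\,\eta(g,g'z).\end{equation}
So the elements $g$ with $\eta(g,\cdot)=0$ form a subgroup $Q$, which contains $C$.

Let $\chi'$ be a weight, possibly zero, that is not a positive multiple of $\chi\circ L$. We claim that $Q$ contains every $g\in\exp(\mk{n}\cap\mk{u}_{\chi'})$. Choose $a\in C$ with $\chi(Lh(a))<0$, and with $\chi'(h(a))>0$ if $\chi'\ne0$. If $\chi'\neq0$, then $a^{-k}ga^k\to1$. If $\chi'=0$, then $g$ is the product of an element of $C$ and an element centralizing $C$. In both cases $|a^{-k}ga^k|=o(k)$, and the argument using \eqref{contract} proves the claim.

Next, $Q$ does not contain $N$. Otherwise $Q=G$. Then the map $\Sigma\to M$, $(z,g_2)\mapsto g_2^{-1}\cdot0$, is invariant under the first action and equivariant under the second. It factors through $Z'$ and yields a $G$-invariant probability measure on $M$, which is absurd.

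Let $N_j$ be the last term of the lower central series of $N$ that is not contained in $Q$. Let $n\in N_j$ and $g\in Q\cap N$. We have $gn=n'ng$ with $n'\in N_{j+1}\subset Q$. Applying \eqref{eta} to both sides gives
\[\eta(n,gz)=\tau(h\alpha(g,z))\,\eta(n,z).\]
Thus $Z_n=\{z\mid\eta(n,z)\ne0\}$ is invariant under $Q\cap N$, and on this set
\[\chi(h\alpha(g,z))=\log|\eta(n,gz)|-\log|\eta(n,z)|.\]
For $c\in C$ we have $cZ_n=Z_{cnc^{-1}}$. The essential union of the $Z_n$, $n\in N_j$, is therefore $C$-invariant. It has positive measure, so it is conull by Lemma \ref{mautner}. Countably many of the $Z_n$ cover it, and hence $\chi\circ h\alpha$ is a coboundary on $Q\cap N$.

Now fix a weight $\chi'$ and let $\chi$ vary. Since $L$ is invertible, we have shown that $\chi\circ h\alpha$ is tight on $\exp(\mk{n}\cap\mk{u}_{\chi'})$ for all $\chi\in\Phi$, except possibly for those on one open ray. Every weight is a sum of elements of $\Phi$. So $\Phi$ spans $A^*$, and by \eqref{unimod} there is a relation $\sum_{\chi\in\Phi}m_\chi\chi=0$ with all $m_\chi>0$. It follows that the elements of $\Phi$ outside any given ray still span $A^*$. Hence $h\alpha$ itself is tight on $\exp(\mk{n}\cap\mk{u}_{\chi'})$. The group $N$ is a product of finitely many such sets, so $h\alpha$ is tight on $N$, and Lemma \ref{ms} applies.
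\end{proof}

Let $\theta:Z\to T$ be a transfer function given by Proposition \ref{ntight}, and conjugate the cocycle of Lemma \ref{straight} by $s_{\theta(z)}$. We obtain a cocycle in {\em normal form}, that is,
\[\alpha(C\times Z)\subset G_0\qquad\text{and}\qquad\alpha(N\times Z)\subset N.\]
It need not be integrable, but it differs from an integrable cocycle by two factors of length $\OP(1)$. Put $\beta(t,z)=h\alpha(s_t,z)$. As $N$ is normal, $\beta(t,\cdot)$ is $N$-invariant, we have $h\alpha(g,z)=\beta(h(g),z)$, and
\begin{equation}\label{beta}\beta(t+\delta,z)=\beta(t,z)+\beta(\delta,s_tz).\end{equation}
Applying Lemma \ref{drift} to lifts of a basis of $T$, we get
\begin{equation}\label{sublin}\beta(t,z)=Lt+\oP(\rho)\qquad\text{for }|t|=O(\rho).\end{equation}

\section{Rigidity of the height}

We first show that boxes are mapped to boxes. We keep the ergodic coupling of Section \ref{s_normal}, with $\alpha$ in normal form.

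\begin{lem}\label{cartan}
For $c\in C$ with $|c|_C=O(\rho)$, we have $\alpha(c,z)=c'n$, where $c'\in C$, $n\in E_0$, $|c'|_C=\OP(\rho)$ and $\log\|n\|=\oP(\rho)$.
\end{lem}
\begin{proof}
Let $\alpha_0$ be the integrable cocycle. For $|g|\le r$, with $r$ an integer, $|\alpha_0(g,\cdot)|/r$ is dominated by an average of translates of a fixed integrable function. These functions are thus uniformly integrable.

Fix $\eps,\delta>0$, and cut $c$ into $k$ factors $c_i\in C$ of length $O(1+\rho/k)$. By uniform integrability, we can fix $k$ so that $\PP(|\alpha_0(c_i,\cdot)|>\delta\rho)\le\eps/k$ for large $\rho$. Then, with probability $\ge1-2\eps$ for large $\rho$, the element $\alpha(c,z)$ is a product of $k$ elements of $G_0$ of length $\le2\delta\rho$. By \eqref{norm} for $G_0$, whose constant does not depend on $k$, we get $\log\|\alpha(c,z)\|=\oP(\rho)$.

We also have $|\alpha(c,z)|=\OP(\rho)$. Since $G/E=C/(C\cap E)$, there is $c'\in C$ with $|c'|_C=\OP(\rho)$ and $n=c'^{-1}\alpha(c,z)\in E_0$. The bound on $\|n\|$ follows from \eqref{norm}.
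\end{proof}

\begin{prop}\label{image}
Fix $m$. Let $\Delta\in T^m$ vary with $\rho$ so that its entries are $O(\rho)$, and so that for one entry $t$, the point $Lt/\rho$ stays in a compact set of regular elements. For every $\eps>0$ there is $\kappa$ such that, for large $\rho$ and all $g\in\exp\Omega(\Delta,\rho)$,
\[\PP\Big(\alpha(g,z)\in\exp\big(\kappa\,\Omega(\beta(\Delta,z),\rho)\big)\Big)\ge1-\eps.\]
\end{prop}
\begin{proof}
Write $\Omega_z=\Omega(\beta(\Delta,z),\rho)$. It is an $N$-invariant function of $z$. By \eqref{sublin}, all parts of Lemma \ref{box} apply to it with probability tending to 1. By parts (\ref{b1}) and (\ref{b2}) of that lemma and the cocycle identity, we can suppose that $g$ is an atom.

If $g=\exp(x\rho^{w_j}f_j)$, then $g\in C\cap N$ has length $O(\rho)$, and we conclude by Lemmas \ref{cartan} and \ref{box}(\ref{b4}).

Otherwise $g=s_t^{-1}bs_t$, where $t$ is $0$ or an entry of $\Delta$, and $b$ lies in a fixed compact subset of $N$. Put $t'=\beta(t,z)=\beta(t,gz)$. By the same two lemmas, $\alpha(s_t,z)=s_{t'}n_1$ and $\alpha(s_t,gz)=s_{t'}n_2$, with $n_1,n_2\in\exp(\OP(1)\Omega_z)$. From $s_tg=bs_t$ we get
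\[\alpha(g,z)=n_2^{-1}\,\big(s_{t'}^{-1}\alpha(b,s_tz)s_{t'}\big)\,n_1.\]
The element $\alpha(b,s_tz)\in N$ has length $\OP(1)$. So the middle factor lies in $\exp(\OP(1)\Omega_z)$, by the definition of the generators.
\end{proof}

Since a coupling preserves volume, the two boxes must have about the same size. This is what determines $\beta$.

\begin{proof}[Proof of Theorem \ref{height}]
First suppose that the coupling is ergodic. Put both cocycles in normal form, and let $L,\beta$ and $L',\beta'$ be the associated data. Consider a point $x\in A_{\mathrm{gen}}$ such that $Lx\in A_{\mathrm{gen}}$ and both $Lx$ and $L'Lx$ are regular. Such points are dense. Choose small closed balls $O$ and $O'$ centered at $x$ and $Lx$, with $LO$ in the interior of $O'$, such that $O'$ and $L'O'$ consist of regular elements. We also require that Lemma \ref{volume} holds on neighborhoods of $O$ and $O'$, with data $(\ell,a)$ and $(\ell',a')$ respectively. Write $V_\rho(t)=\log\vol\Omega(t,\rho)$.

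We claim that, uniformly for $t\in T\cap\rho O$ and $t'\in T\cap\rho O'$,
\begin{equation}\label{onesided}
V_\rho(\beta(t,z))\ge V_\rho(t)-\OP(1),\qquad V_\rho(\beta'(t',z'))\ge V_\rho(t')-\OP(1).
\end{equation}
Fix $\eps$, and take $\kappa$ from Proposition \ref{image}. Suppose that the event
\[\beta(t,z)\in\rho O',\qquad V_\rho(\beta(t,z))\le V_\rho(t)-R\]
has probability $\ge2\eps$. Let $S'_z=\exp(\kappa\Omega(\beta(t,z),\rho))$ on this event, and $S'_z=\emptyset$ elsewhere. Apply Lemma \ref{count} with $S=\exp\Omega(t,\rho)$ and $B\subset N$. By Lemma \ref{box}, we obtain $\vol(S)\le\kappa'e^{-R}\vol(S)$, so $R$ is bounded in terms of $\eps$. With \eqref{sublin}, this proves the first inequality. The second is symmetric.

We next check that $\beta$ and $\beta'$ are inverse to each other, up to a bounded error. Define $H$ on $\Sigma=Z'\times G$ by $H(z',g_1)=h(g_1)$. If $\omega$ has coordinate $z'$, then
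\[H(g\cdot\omega)=H(\omega)-h(g),\qquad H(g'*\omega)=H(\omega)+\beta'(h(g'),z').\]
In particular, on the subset $Z\times N$ of $\Sigma=Z\times G$, the function $H$ is almost everywhere equal to a function $j(z)$. Pick $\omega=(z,b)$ uniformly in $Z\times B$. The law of its coordinate $z'$ is absolutely continuous. Evaluating $H$ at $s_t\cdot(s_{\beta(t,z)}*\omega)\in\{s_tz\}\times N$ gives
\begin{equation}\label{inverse}\beta'(\beta(t,z),z')=t+j(s_tz)-j(z).\end{equation}

Now let $t$ be uniformly distributed in $T\cap\rho O$, independently of $\omega$. We claim that the second inequality in \eqref{onesided} remains valid at the random point $t'=\beta(t,z)$. Given $\eps$, choose $R$ such that $|j(s_tz)-j(z)|\le R$ with probability $\ge1-\eps$. For fixed $\omega$, \eqref{inverse} shows that $t\mapsto\beta(t,z)$ has multiplicity bounded in terms of $R$ on this event. Let $\mathcal{B}(\omega)$ be the set of $t'\in T\cap\rho O'$ with $V_\rho(\beta'(t',z'))<V_\rho(t')-R'$. By \eqref{onesided}, its expected density in $T\cap\rho O'$ is as small as we wish for $R'$ and $\rho$ large. The sets $T\cap\rho O$ and $T\cap\rho O'$ have comparable cardinalities. So we can choose $R'$ such that $\beta(t,z)\in\mathcal{B}(\omega)$ has probability $\le2\eps$ for large $\rho$, which proves the claim.

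Combining the two inequalities with \eqref{inverse} and Lemma \ref{volume}, we find
\[\ell'(\beta(t,z))-\ell(t)+(a'-a)\log\rho=\OP(1).\]
For fixed $\delta\in T$, the total variation distance between the laws of $t$ and $t+\delta$ tends to 0. So the same estimate holds at $t+\delta$, with the same bounds. Subtracting and using \eqref{beta}, we get
\[\ell'(\beta(\delta,s_tz))-\ell(\delta)=\OP(1),\]
with bounds independent of $\delta$. But the law of this variable does not depend on $\rho$. Hence the family $\ell'(\beta(\delta,\cdot))-\ell(\delta)$, $\delta\in T$, is tight.

By \eqref{sublin}, this forces $\ell=\ell'\circ L$, and thus $V(Lx)=V(x)$. By density, $L\in\mathcal{W}$. As $x$ varies, the forms $\ell'$ have maximum $V$, so they span $A^*$. Therefore $\beta(\delta,\cdot)-L\delta$ is tight, and so is $h\alpha(g,\cdot)-Lh(g)$ for $g\in G$. This conclusion is invariant under cohomology.

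For a general coupling, we apply the above to each ergodic component. The resulting $L(z)$ is measurable, being given by Birkhoff averages. Since cocycles are continuous in measure, tightness can be tested on a countable dense subset of $G$. By dominated convergence, the cocycle $h\alpha(g,z)-L(z)h(g)$ is tight on all of $Z$. Lemma \ref{ms} concludes the proof.
\end{proof}

\section{Approximate subgroups and the structure of $\Lambda$}

In this section we prove the following theorem, and then deduce Theorem \ref{main}.

\begin{thm}\label{tech}
Let $\Gamma$ be modelled on a model group $G$, and let $\Lambda$ be integrably measure equivalent to $\Gamma$. Then some finite index subgroup of $\Lambda$ has a homomorphism to $A$ whose kernel is locally virtually nilpotent and of finite Hirsch length.
\end{thm}

\subsection{The self-coupling}

Let $\Xi_0$ be the given coupling of $\Lambda$ and $\Gamma$. Then $\Xi=(\Xi_0\times\hat G)/\Gamma$ is a coupling of $\Lambda$ and $G$. Using relatively compact Borel sections of $\hat G/G$ and $\hat G/\Gamma$, we get cocycles
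\[c:\Lambda\times X\to G,\qquad c':G\times Y\to\Lambda,\]
where $X=X_0\times\hat G/G$ and $Y=Y_0\times\hat G/\Gamma$. We have $\int|c(\lambda,\cdot)|=O(|\lambda|)$. For $|g|\le1$, the element $c'(g,y)$ is one of the $c_0'(\gamma,y_0)$, where $\gamma$ ranges over a fixed finite set.

The space $\Sigma=(\Xi\times\Xi)/\Lambda$ is a self-coupling of $G$, with $Z=Y\times X$ and
\[\alpha(g,(y,x))=c(c'(g,y),x).\]
The flip exchanges its two actions, and it is integrable by Fubini's theorem. Note also that $\Lambda$ is amenable, since it is measure equivalent to the amenable group $\Gamma$.

\begin{lem}\label{psi}
There are a finite index subgroup $\Lambda_0\subset\Lambda$, a homomorphism $\psi:\Lambda_0\to A$ and a constant $R$ such that $\PP(|h(c(\lambda,\cdot))|\le R)\ge0.99$ for all $\lambda\in\Ker(\psi)$.
\end{lem}
\begin{proof}
Take $L,\varphi$ from Theorem \ref{height}, and put $\Theta(z,g_2)=h(g_2)-\varphi(z)$. Then
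\[\Theta(g\cdot(g'*\omega))=\Theta(\omega)+Lh(g)-h(g').\]
View $\Theta$ and $L$ as $\Lambda$-invariant functions on $\Xi^2=(X\times G)^2$. At the point $((x,g_1),(x',g_2))$, we have $L=L(x,x')$ and $\Theta=\Theta_0(x,x')-Lh(g_1)+h(g_2)$, for some function $\Theta_0$. Invariance under $\Lambda$ reads
\begin{equation}\label{pair}
h(c(\lambda,x'))-L(x,x')\,h(c(\lambda,x))=\Theta_0(x,x')-\Theta_0(\lambda x,\lambda x').
\end{equation}

On $\Xi^3/\Lambda$, with indices denoting pairs of factors, consider $\Theta_{13}-\Theta_{23}-L_{23}\Theta_{12}$. This function is invariant under the second and third copies of $G$, so it descends to the finite measure space $Y\times X\times X$. An element $g$ of the first copy adds to it the invariant quantity $(L_{13}-L_{23}L_{12})h(g)$. By Poincar\'e recurrence, $L_{13}=L_{23}L_{12}$. Hence $L(x,x')=J(x')J(x)^{-1}$ for some $J:X\to\mathcal{W}$. The level sets of $J$ are permuted by $\Lambda$. Let $\Lambda_0$ be the kernel of this permutation action.

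Then $\tilde h(\lambda,x)=J(x)^{-1}h(c(\lambda,x))$ is a cocycle of $\Lambda_0$, and by \eqref{pair} the family $\tilde h(\lambda,x')-\tilde h(\lambda,x)$ is tight. So there are $R_0$ and points $q(\lambda)\in A$ such that
\[\PP\big(|\tilde h(\lambda,\cdot)-q(\lambda)|\le R_0\big)\ge0.99\qquad\text{for all }\lambda\in\Lambda_0.\]
The cocycle identity gives $|q(\lambda\lambda')-q(\lambda)-q(\lambda')|\le3R_0$. As $\Lambda_0$ is amenable, $q$ is at bounded distance from a homomorphism $\psi$.
\end{proof}

\subsection{Transporting the boxes}

\begin{prop}\label{approx}
There are a constant $\kappa_*$ and finite symmetric sets $\mathcal{A}_\rho\subset\Lambda$, defined for large integers $\rho$, such that $\#(\mathcal{A}_\rho^2)\le\kappa_*\#\mathcal{A}_\rho$, and such that each element of $\Ker(\psi)$ belongs to $\mathcal{A}_\rho$ for all large $\rho$.
\end{prop}
\begin{proof}
Choose a finite $\mathcal{W}$-invariant set $P\subset A$ of regular elements, whose convex hull is a neighborhood of 0. For $x\in P$, let $t_x$ be a point of $T$ nearest to $\rho x$. Put $\Omega_\rho=\Omega((t_x)_{x\in P},\rho)$. Every nonzero weight is negative at some point of $P$. So, as in the proof of Lemma \ref{box}(\ref{b4}), any compact subset of $\mk{n}$ lies in $\Omega_\rho$ for large $\rho$. Let $B_\kappa$ be the ball of radius $\kappa$ in $G$, and set
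\[M_\rho(\kappa)=B_\kappa\exp(\kappa\Omega_\rho)B_\kappa.\]

On almost every ergodic component of $\Sigma$, Theorem \ref{height} gives $\beta(t_x,z)=t_{Lx}+\OP(1)$. Let $g$ be uniformly distributed in $\exp(\Omega_\rho)$, independently of $z$. Proposition \ref{image} and Lemma \ref{box}(\ref{b3}) give, on this component,
\[\lim_{\kappa\to\infty}\limsup_{\rho\to\infty}\PP\big(\alpha(g,z)\notin M_\rho(\kappa)\big)=0.\]
Here the factors $B_\kappa$ absorb the passage from the normal form back to $\alpha$. By Fatou's lemma and dominated convergence, the same holds on all of $Z$. Fix $\kappa$ such that this probability is $\le10^{-3}$ for large $\rho$, and such that $s_t\in B_\kappa$ whenever $|t|\le R$. Write $M_\rho=M_\rho(\kappa)$, and define
\[\mathcal{A}_\rho=\{\lambda\in\Lambda\mid\PP(c(\lambda,\cdot)\in M_\rho)\ge0.9\}.\]
This set is symmetric because $M_\rho$ is. By Lemma \ref{psi}, it contains any given element of $\Ker(\psi)$ once $\rho$ is large.

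If $\lambda\in\mathcal{A}_\rho^2$, then $c(\lambda,\cdot)\in M_\rho^2$ with probability $\ge0.8$. By Lemma \ref{box}, we have $\vol(B_1M_\rho^2B_1)=O(\vol\Omega_\rho)$. So Lemma \ref{count}, applied to $c$, gives $\#(\mathcal{A}_\rho^2)=O(\vol\Omega_\rho)$.

On the other hand, the formula for $\alpha$ and Markov's inequality show that $c'(g,y)\notin\mathcal{A}_\rho$ with probability at most $10^{-2}$. So the set of $g\in\exp(\Omega_\rho)$ such that $\PP(c'(g,\cdot)\in\mathcal{A}_\rho)\ge1/2$ fills at least half of $\exp(\Omega_\rho)$. Lemma \ref{count}, applied to $c'$, gives $\vol\Omega_\rho=O(\#\mathcal{A}_\rho)$.
\end{proof}

We use the structure theorem for approximate groups in the following form.

\begin{thm}[{\cite[Theorem 1.6 and Corollary 1.7]{BGT}}]\label{bgt}
For every $\kappa_*$ there is an integer $m$ with the following property. If $\mathcal{A}$ is a nonempty finite subset of a group and $\#(\mathcal{A}^2)\le\kappa_*\#\mathcal{A}$, then $\mathcal{A}$ is covered by $m$ cosets of a subgroup which, modulo a finite normal subgroup, is nilpotent of class $\le m$ and generated by $m$ elements.\qed
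\end{thm}

\begin{proof}[Proof of Theorem \ref{tech}]
Let $m$ correspond to the constant $\kappa_*$ of Proposition \ref{approx}. Let $K\subset\Ker(\psi)$ be a subgroup generated by a finite symmetric set $S\ni1$. For large $\rho$ we have $S^m\subset\mathcal{A}_\rho$, so $S^m$ meets at most $m$ cosets of a subgroup $\Lambda_1$ as in Theorem \ref{bgt}. In a connected graph with more than $m$ vertices, a ball of radius $m$ has more than $m$ vertices. Applying this to the Schreier graph, we find $[K:K\cap\Lambda_1]\le m$. Thus $K$ is virtually nilpotent, and its Hirsch length is bounded in terms of $m$ alone.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
An integrable measure equivalence remains one after passing to a finite index subgroup. So, by Proposition \ref{envelope} and Theorem \ref{tech}, $\Lambda$ is virtually an extension of a locally virtually nilpotent group of finite Hirsch length by a finitely generated abelian group. It is thus elementary amenable of finite Hirsch length. By the theorem of Hillman and Linnell \cite{HL}, in the form given by Wehrfritz \cite{We}, $\Lambda/\Lambda^\sharp$ then has a finite index subgroup with a finite series whose factors are torsion-free abelian of finite rank. Being finitely generated, $\Lambda/\Lambda^\sharp$ belongs to $\mathcal{R}$.
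\end{proof}

\begin{proof}[Proof of Corollary \ref{qi}]
Quasi-isometric amenable groups are integrably measure equivalent, so (\ref{q1}) follows from Theorem \ref{main}.

For (\ref{q2}), we use two results of Kropholler \cite{Kr}: virtually solvable groups of type $\FP_\infty$ are virtually of type FP and belong to $\mathcal{R}$, and the finite subgroups of an elementary amenable group of type $\FP_\infty$ have bounded order. By the first result, Theorem \ref{main} applies to $\Lambda$. Type $\FP_\infty$ is a quasi-isometry invariant \cite{Al}, so $\Lambda^\sharp$ is finite by the second. Hence $\Lambda$ is virtually solvable.

In (\ref{q3}), we now know that $\Lambda$ has a solvable finite index subgroup of type FP. This subgroup is quasi-isometric to a Poincar\'e duality group, and so it is itself one \cite{Ge}. Solvable Poincar\'e duality groups are polycyclic \cite{Bi}.
\end{proof}

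\end{document}
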